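# Differences of singular moduli have polynomially many prime factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x_1\ne x_2$ be singular moduli, and let $\Delta$ be the larger absolute value of their discriminants. We prove that, for large $\Delta$, the norm of $x_1-x_2$ has more than $\Delta^\kappa$ distinct prime factors, where $\kappa>0$ is absolute. The result is unconditional and effective, and it holds for arbitrary orders. It implies Campagna's uniformity conjecture for singular $S$-units. The same bound holds for the discriminants and resultants of the Yui–Zagier class polynomials.

## 1. Introduction

A singular modulus is the $j$-invariant of a CM elliptic curve. Gross and Zagier [GZ] factored the norm of a difference of two singular moduli. Yui and Zagier [YZ] conjectured analogues for Weber class invariants, which were proved by Li–Yang [LY] and Li–Yang–Ye [LYY]. These formulas show that the prime factors are small, and they express each exponent as a lattice point count. They do not say how many of these counts are nonzero.

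The best previous results on this question are as follows.

* Habegger [Ha] proved that only finitely many singular moduli are units, and Bilu–Habegger–Kühne [BHK] proved that none is. Li [Li] proved that $x_1-x_2$ is never a unit. When both moduli vary, this gives one prime factor, and I know of no stronger general result.
* Herrero, Menares and Rivera-Letelier [HMR] proved that, for a *fixed* $x_2$ and a *fixed* finite set of primes $S$, only finitely many differences $x_1-x_2$ are $S$-units. Their proof is ineffective.
* Campagna [Ca] made this effective for certain special sets $S$, assuming GRH when $x_2=0$. His *uniformity conjecture* states that, for each $s$, only finitely many singular moduli are $S$-units for some set $S$ of $s$ primes.

We prove a bound that is effective, uniform in $x_1$, $x_2$ and $S$, and of polynomial strength.

**Theorem 1.** *For every $\varepsilon\in(0,1)$ there are effectively computable $\kappa>0$ and $\Delta_0$ with the following property. Let $x_1\neq x_2$ be singular moduli of discriminants $D_1,D_2$, with $\Delta=\max(|D_1|,|D_2|)\ge\Delta_0$. Put $\mathcal N=|N_{\mathbb Q(x_1,x_2)/\mathbb Q}(x_1-x_2)|$. Then $\mathcal N>1$, and for every set $S$ of at most $\Delta^\kappa$ primes,*
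$$\prod_{p\in S}p^{\operatorname{ord}_p\mathcal N}\le \mathcal N^{\varepsilon}.$$
*In particular, $\mathcal N$ has more than $\Delta^\kappa$ distinct prime factors.*

So if $x_1-x_2$ is an $S$-unit, then $\Delta\le C(1+|S|)^C$ for an absolute effective constant $C$. Taking $x_2=0$ proves Campagna's conjecture. Since $\log\mathcal N\le\Delta^{O(1)}$, the lower bound is optimal apart from the value of $\kappa$. Our $\kappa$ is small, and we do not compute it.

For $D\equiv1\pmod 8$ with $3\nmid D$, let $P_D\in\mathbb Z[X]$ be the Weber class polynomial of [YZ]. Its discriminant and resultants are the integers factored in [LY, LYY].

**Theorem 2.** *There is an effective $\kappa>0$ such that, for all effectively large $\Delta$, each of the integers $\operatorname{disc}P_D$ (with $\Delta=|D|$) and $\operatorname{Res}(P_{D_1},P_{D_2})$ (with $D_1\ne D_2$) has more than $\Delta^\kappa$ distinct prime factors.*

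For an algebraic number $\alpha$ that is not a singular modulus, one also expects $x-\alpha$ to be an $S$-unit only finitely often. This is known for $S=\emptyset$ [Ha]. For general $S$ it is known only under a conjecture on $p$-adic approximation [HMR]; see also [W, Remark 1]. We do not prove finiteness, but we show unconditionally that the exceptions grow like a tower of exponentials.

**Theorem 3.** *Let $\alpha\in\overline{\mathbb Q}$ and let $S$ be a finite set of primes. The number of discriminants $|D|\le X$ for which $x-\alpha$ is an $S$-unit for some singular modulus $x$ of discriminant $D$ is $O_{\alpha,S}(\log^*X)$, where $\log^*$ is the iterated logarithm.*

### The main estimate

For each place $v$ of $\mathbb Q$, fix an embedding $\overline{\mathbb Q}\subset\mathbb C_v$. Put
$$\lambda_p(x,y)=-\log|x-y|_p,\qquad \lambda_\infty(x,y)=\log^+\frac{\max(1,|x|,|y|)}{|x-y|}.$$
Let $m_v$ be the average of $\lambda_v(x_1^\sigma,x_2^\sigma)$ over $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$. Let $H=\max(h(x_1),h(x_2))$, where $h$ is the absolute logarithmic Weil height.

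**Theorem 4.** *For every $\varepsilon>0$ there are effective $\kappa>0$ and $\Delta_0$ such that*
$$m_\infty+\sum_{p\in S}m_p\le\varepsilon H$$
*whenever $\Delta\ge\Delta_0$ and $|S|\le\Delta^\kappa$.*

The comparison of local terms with the height follows [Ha, BHK, HMR]. The new ingredient is a bound of the shape
$$m_p\ll\frac{H}{\log\Delta}\cdot\frac{\log p}{p},$$
up to terms that are harmless after summing over $S$ (Proposition 12). To obtain a power of $\Delta$, we can lose only a constant factor in this bound. A possible Siegel zero enlarges $m_p$, but it enlarges $H$ correspondingly, as in [GS]. This is why the result is effective.

We count isomorphisms modulo $p$ by a mass formula, in the spirit of [GZ, HY]. We then apply a sieve of Erdős–Shiu type [Sh]. The idea of sieving correlations of torus orbits appears in Khayutin's work [Kh].

**Conventions.** Implied constants are effective, and they are absolute unless stated otherwise. The symbol $\Delta^{o(1)}$ denotes a quantity that is $O_\delta(\Delta^\delta)$ for every $\delta>0$. We assume that $\Delta$ is large. The divisor function is $\tau$.

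We often use the following fact.

**(Q)** If an integer polynomial of degree at most 2 is nonzero modulo a prime $\ell$, then its roots modulo $\ell^k$ lie in at most two classes modulo $\ell^{\lceil k/2\rceil}$.

To see this, write the polynomial over $\overline{\mathbb Z}_\ell$ as a product of two primitive factors of degree at most 1. At a root, one factor has valuation at least $k/2$. Consequently, a primitive quadratic polynomial has at most $\tau(m)(1+Z/\sqrt m)$ roots modulo $m$ in an interval of length $Z$.

## 2. Heights and $L$-values

Write $D_i=f_i^2d_i$ with $d_i$ fundamental, and let $K_i=\mathbb Q(\sqrt{d_i})$ have character $\chi_i$. Let $K=K_1K_2$, and let $F$ be its maximal real subfield. Put $L(s)=\zeta_K(s)/\zeta_F(s)$. There are two cases, called "big" and "small" CM in [LYY].

* **Case A:** $K_1\neq K_2$. Here $L(s)=L(s,\chi_1)L(s,\chi_2)$.
* **Case B:** $K_1=K_2$. Here $L(s)=L(s,\chi_1)$.

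Let $L_\ell$ be the Euler factor of $L(s)$ at $\ell$, evaluated at $s=1$. Put $\mathcal H=H/\log\Delta$. By [BHK, §4] we have $H\gg\log\Delta$, so $\mathcal H\gg1$.

**Lemma 5.** *We have*
$$\frac1{L(1)}\prod_{\ell\le\Delta}L_\ell\ll\mathcal H.\tag{2.1}$$
*In particular $1/L(1)\le\mathcal H\Delta^{o(1)}$. Moreover, if $\chi$ is a real nonprincipal character modulo $m$ and $m\le y\le z$, then*
$$\sum_{y<\ell\le z}\frac{\chi(\ell)}{\ell}\le O(1).\tag{2.2}$$

*Proof.* By [MV, Theorem 11.4], for $1\le s\le2$ we have
$$\frac{L'}{L}(s,\chi)=\frac1{s-\beta}+O(\log m).$$
Here $\beta<1$ is the exceptional zero, and terms involving $\beta$ are omitted if there is none. We also have the elementary estimate
$$\log L(1+1/\log y,\chi)=\sum_{\ell\le y}\chi(\ell)/\ell+O(1).$$
Integrating $L'/L$ gives (2.2). It also gives
$$\frac1{L(1,\chi_i)}\prod_{\ell\le\Delta}\Big(1-\frac{\chi_i(\ell)}\ell\Big)^{-1}\ll1+\frac1{(1-\beta_i)\log\Delta}.\tag{2.3}$$

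The height $h(x_i)$ is at least 12 times the stable Faltings height, up to $O(1)$. The Chowla–Selberg formula for orders [NT] therefore gives
$$h(x_i)\ge3\log|d_i|+6\frac{L'}{L}(1,\chi_i)-O(1);$$
see [BHK, §4]. Hence $1/(1-\beta_i)\ll H$, and (2.3) is $O(\mathcal H)$. In Case A, Landau's theorem [MV, Theorem 11.7] shows that (2.3) is $O(1)$ for at least one $i$. This proves (2.1). ∎

## 3. Counting isomorphisms

The average $m_v$ is a mean of at most four averages over $\operatorname{Gal}(\overline{\mathbb Q}/K)$-orbits of pairs, all with the same $D_1,D_2,H$. In §§3–7 we may therefore average over one such orbit.

Let $E_i$ have invariant $x_i$. Identify $\operatorname{End}E_i$ with an order $O_i\subset K_i$ through its action on the Lie algebra. Fix a place $v$.

### The lattice

If $v=\infty$, put $D_i'=D_i$ and $\Lambda=\operatorname{Hom}(H_1(E_1,\mathbb Z),H_1(E_2,\mathbb Z))$, with quadratic form $q=\det$.

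If $v=p$, put $s_i=\operatorname{ord}_pf_i$ and $D_i'=p^{-2s_i}D_i$. Call $p$ *essential* if it splits in neither $K_i$ and, in Case B, also $s_1=s_2$. The other primes are handled in Lemma 9, and until then we assume that $p$ is essential. The reductions $\bar E_i$ over $\overline{\mathbb F}_p$ are then supersingular. Put $\Lambda=\operatorname{Hom}(\bar E_1,\bar E_2)$ and $q=\deg$. This lattice has Gram determinant $p^2$. The form $q$ is anisotropic at $p$, and $\Lambda_p$ consists of all vectors with $q\in\mathbb Z_p$.

For either kind of place, put
$$V=\Lambda\otimes\mathbb Q,\qquad \langle g,g\rangle=2q(g),\qquad \Delta'=\max|D_i'|,\qquad \phi_i=\sqrt{D_i'}.$$
The orders of discriminant $D_i'$ act on $\Lambda$ by composition. For $\ell\ne v$ we have
$$\Lambda_\ell=\operatorname{Hom}(T_\ell E_1,T_\ell E_2)\cong(M_2(\mathbb Z_\ell),\det),$$
and $T_\ell E_i$ is free of rank one over $O_i\otimes\mathbb Z_\ell$.

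### The invariant

Let $T$ be the norm one torus of $K/F$, regarded over $\mathbb Q$. We define an isometric action of $T$ on $V$ and a $T$-invariant map $\pi$.

**Case A.** The space $V$ is a line over $K=K_1\otimes K_2$, and $T$ acts by scalars. There is a unique Hermitian form $q_F:V\to F$ with trace $q$. Let $\theta g=\phi_2g\phi_1$, so that $F=\mathbb Q(\theta)$ and $\theta^2=D_1'D_2'$. Put $\pi(g)=\frac12\langle g,\theta g\rangle$. Then $q_F=\frac12(q+\pi/\theta)$. For $g\in\Lambda$ with $q(g)=1$ we have $\pi(g)=\frac12\operatorname{tr}(g^{-1}\phi_2g\phi_1)\in\mathbb Z$. Set
$$n(u)=D_1'D_2'-u^2,\qquad \mathcal D=4D_1'D_2',\qquad U=\sqrt{D_1'D_2'},$$
$$\mathcal B=\{u\in\mathbb Z:|u|\le4U\},\qquad \Theta_u(\mu_1,\mu_2,z)=z^2-D_1'\mu_1^2+2u\mu_1\mu_2-D_2'\mu_2^2.$$

**Case B.** Write $V=V^+\perp V^-$, where $V^+=\operatorname{Hom}(E_1,E_2)\otimes\mathbb Q$ consists of the $K$-linear maps and $V^-$ of the antilinear maps. Let $T$ act trivially on $V^+$ and by scalars on $V^-$. Choose a reduced basis $g_1,g_2$ of $\Lambda^+=\Lambda\cap V^+$, so that
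$$Q(\mu)=q(\mu_1g_1+\mu_2g_2)=a\mu_1^2+b\mu_1\mu_2+c\mu_2^2,\qquad |b|\le a\le c.$$
Put $\pi(g)=(\langle g,g_1\rangle,\langle g,g_2\rangle)$, and set
$$\mathcal D=4ac-b^2,\qquad n(u)=\mathcal D-cu_1^2+bu_1u_2-au_2^2,\qquad U=\sqrt c,$$
$$\mathcal B=\{u\in\mathbb Z^2:|u_1|\le4\sqrt a,\ |u_2|\le4U\},\qquad\Theta_u(\mu_1,\mu_2,z)=z^2+z\,u\cdot\mu+Q(\mu).$$
If $q(g)=1$ and $\pi(g)=u$, then the component $g^-\in V^-$ satisfies $q(g^-)=n(u)/\mathcal D$.

We need the local structure of $\Lambda^+$. Fix $\ell$, and suppose by symmetry that $r=\operatorname{ord}_\ell(f_1/f_2)\ge0$. Then $\operatorname{Hom}(E_1,E_2)\otimes\mathbb Z_\ell$ is $O_2\otimes\mathbb Z_\ell$, equipped with $\ell^r$ times a unit times the norm form. It equals $\Lambda^+_\ell$ when $\ell\ne v$. At $\ell=v=p$ it has index $p^{s_1}$ in $\Lambda_p^+$, which is $O_K\otimes\mathbb Z_p$ with a unit times the norm form. Hence $\mathcal D=\operatorname{lcm}(|D_1'|,|D_2'|)$. For $v=p$ we also get
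$$p\nmid\gcd(a,b,c),\qquad p^2\nmid a,\qquad p\mid a\Rightarrow p\mid d_1.\tag{3.1}$$

**Both cases.** We have
$$\Delta'\le\mathcal D\le4\Delta'^2,\qquad |\mathcal B|\asymp\mathcal D^{1/2},\qquad \mathcal D^{1/4}\ll U\ll\mathcal D^{1/2},$$
and $n(u)\ll\mathcal D$ on $\mathcal B$.

A *line* means $\mathcal B$ itself in Case A, and a subset of $\mathcal B$ with $u_1$ fixed in Case B. We write $w$ for the free coordinate on a line, so $|w|\le4U$. On each line, $n$ is a quadratic polynomial in $w$ whose leading coefficient has size $\asymp\mathcal D/U^2$.

Suppose that $n(u)\ne0$. Then
$$X_u=\{g:q(g)=1,\ \pi(g)=u\}$$
is a $T$-torsor. For $g\in X_u$, the form $\Theta_u$ is the restriction of $q$ to the span of $g\phi_1,-\phi_2g,g$ in Case A, and of $g_1,g_2,g$ in Case B. Its Gram determinant is $8n(u)$ or $2n(u)$ respectively. Let $e(u)$ be the gcd of the $2\times2$ minors of its Gram matrix. It divides both $\mathcal D$ and $8n(u)$.

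Give $X_u$ the Leray form $dg/(dq\,d\pi)$, where $dg$ gives $\Lambda$ covolume 1. Let $W_\ell(u)$ be the resulting volume of $X_u(\mathbb Q_\ell)\cap\Lambda_\ell$. This definition also makes sense for $\ell$-adic $u$ with $n(u)\neq0$.

### The mass formula

Let $y$ be a finite idele of $K$, with Artin symbol $\sigma$. Put $y_i=N_{K/K_i}y$, and let $\mathfrak a_i$ be the invertible $O_i$-ideal generated by $y_i$. By the main theorem of complex multiplication, $E_i^\sigma\cong\mathfrak a_i^{-1}\otimes_{O_i}E_i$. This construction commutes with reduction, and $N\mathfrak a_1=N\mathfrak a_2$. So the quadratic lattice attached to the conjugate pair is
$$\mathfrak a_2^{-1}\Lambda\mathfrak a_1=t\Lambda\subset V,\qquad t\in T(\mathbb A_f).$$
In Case A, $t=y_1/y_2=y'/\overline{y'}$, where $y'$ is the conjugate of $y$ over $K_1$. In Case B, $t=\bar y/y$. By Hilbert's Theorem 90, the map $y\mapsto t$ is onto $T(\mathbb A_f)$. The Galois average is therefore the Haar average over $T(\mathbb Q)\backslash T(\mathbb A_f)$.

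Let $R(u)$ be the average of $\#(X_u(\mathbb Q)\cap t\Lambda)$.

**Lemma 6.** *If $n(u)\neq0$, then*
$$R(u)\ll\frac1{|\mathcal B|\,L(1)}\prod_{\ell\ne v}L_\ell W_\ell(u).$$

*Proof.* We may assume that $X_u(\mathbb Q)\neq\emptyset$ and identify $X_u$ with $T$. The Leray form becomes an invariant gauge form defined over $\mathbb Q$. The Tamagawa number of $T$ is 2 [On]. Unfolding gives
$$R(u)=\frac{\operatorname{vol}X_u(\mathbb R)}{2L(1)}\prod_\ell L_\ell W_\ell(u).\tag{3.2}$$

Let $v'\in\{\infty,v\}$, so that $T(\mathbb Q_{v'})$ is compact. We compare with self-dual measures, written $d^*$. If $\delta$ is the Gram determinant of $\Lambda$, then $dg=|\delta|_{v'}^{-1/2}d^*g$. In Case A we have $dq\,d\pi=|\mathcal D|_{v'}^{1/2}d^*q_F$. In Case B we have $d\pi=|\mathcal D|_{v'}^{1/2}d^*g^+$. Rescaling a Hermitian line does not change the self-dual Leray volumes of its nonempty fibres. Hence
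$$\operatorname{vol}X_u(\mathbb Q_{v'})=|\delta\mathcal D|_{v'}^{-1/2}\,c_{v'},$$
where $c_{v'}$ is the self-dual Leray volume of the kernel of the norm from $K\otimes\mathbb Q_{v'}$ to $F\otimes\mathbb Q_{v'}$.

Clearly $c_\infty\ll1$. For $v=p$,
$$c_p=\frac{\operatorname{vol}^*(O_{K,p}^\times)}{\operatorname{vol}^*(N O_{K,p}^\times)}\ll\Big|\frac{\operatorname{disc}K}{\operatorname{disc}F}\Big|_p^{1/2}\ll|\mathcal D|_p^{1/2},$$
because $\operatorname{disc}K/\operatorname{disc}F$ is $d_1d_2$ in Case A and $d_1$ in Case B. Finally, $\delta=1$ if $v=\infty$, and $|\delta|_\infty|\delta|_p=1$ if $v=p$. So the places $\infty$ and $v$ together contribute $O(\mathcal D^{-1/2})$ to (3.2). ∎

## 4. Local densities

For a given line, put $\omega_\ell=\int_{\mathbb Z_\ell}W_\ell\,dw$.

**Lemma 7.** *Let $\ell\ne v$. Let $u$ be $\ell$-integral with $n(u)\neq 0$, and put $k=\operatorname{ord}_\ell n(u)$.*

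**(a)** *If $\ell\nmid2D_1D_2$, then $L_\ell W_\ell(u)=\sum_{i=0}^k\chi_1(\ell)^i$.*

**(b)** *$W_\ell(u)\ll(k+1)\,\ell^{\operatorname{ord}_\ell(e(u))/2}$.*

**(c)** *$W_\ell$ is constant on the class of $u$ modulo $\ell^{2k+3}$.*

**(d)** *On the set where $\ell\nmid2n(u)$, the function $W_\ell$ is a constant $\alpha_\ell\ll1$, except in Case A with $\ell\mid\gcd(D_1,D_2)$. In that case it equals $\alpha_\ell+\beta_\ell\left(\frac u\ell\right)$ there, with $\alpha_\ell,\beta_\ell\ll1$.*

**(e)** *In Case A, $\omega_\ell\le1$. In Case B, $W_\ell\le1$ if $\ell\mid\gcd(a,b,c)$, and on a line with $u_1^2\ne4a$,*
$$\omega_\ell\le\begin{cases}1&\text{if }\ell\mid a,\\[2pt] 1+\frac1\ell\left(\frac{u_1^2-4a}{\ell}\right)&\text{if }\ell\nmid2a(u_1^2-4a),\\[2pt] 1+O(1/\ell)&\text{always.}\end{cases}$$

*Proof.* For a polynomial $P$ over $\mathbb Z_\ell$, write $\operatorname{dens}P=\lim_j\ell^j\operatorname{vol}\{P\equiv0\bmod\ell^j\}$. Let $\psi$ be the standard character of $\mathbb Q_\ell/\mathbb Z_\ell$. We first relate $W_\ell$ to the conic $\Theta_u=0$.

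In Case B, $W_\ell(u)$ is the limit as $j\to\infty$ of
$$\sum_{t,y_1,y_2\in\ell^{-j}\mathbb Z/\mathbb Z}\psi(-t-y\cdot u)\int_{\Lambda_\ell}\psi\big(tq(g)+\langle g,y_1g_1+y_2g_2\rangle\big)\,dg.$$
Let $t$ have order $\ell^i$. The lattice $\Lambda_\ell$ is a sum of two hyperbolic planes, and $\Lambda^+$ is saturated in $\Lambda$. So the integral vanishes unless $y=t\mu$ with $\mu\in(\mathbb Z/\ell^i)^2$, and then it equals $\ell^{-2i}\psi(-tQ(\mu))$. Therefore
$$W_\ell(u)=\operatorname{dens}P_u,\qquad P_u(\mu)=Q(\mu)+u\cdot\mu+1=\Theta_u(\mu_1,\mu_2,1).\tag{4.1}$$

In Case A, $W_\ell$ is the density of the image, under $g\mapsto\frac12\operatorname{tr}(g^{-1}\phi_2g\phi_1)$, of the Haar measure of mass $1-\ell^{-2}$ on $SL_2(\mathbb Z_\ell)$. The $GL_2(\mathbb Z_\ell)$-conjugates of $\phi_2$ are the matrices
$$\begin{pmatrix}y_2&2y_3\\-2y_1&-y_2\end{pmatrix},\qquad y\in\mathbb Z_\ell^3\text{ primitive},\quad y_2^2-4y_1y_3=D_2'.$$
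The Leray measure on this orbit is invariant. Its mass is $\gg1$, as one sees from the points where $y_1$ is a unit. The subgroup $\mathbb Z_\ell^\times SL_2(\mathbb Z_\ell)$ has index at most 4 in $GL_2(\mathbb Z_\ell)$. Hence the distribution of $g^{-1}\phi_2g$ is at most a constant times the Leray measure.

Choose the basis of $T_\ell E_1$ so that $\phi_1$ has coordinates $(1,b_1,c_1)$. Then $u=b_1y_2-2c_1y_1-2y_3$. Eliminating $y_3$ gives $\Theta_u(y_1,1,y_2-b_1y_1)=0$. Therefore
$$W_\ell(u)\ll\operatorname{dens}\Theta_u(\mu_1,1,z).\tag{4.2}$$

(a) In Case A, $\Lambda_\ell$ is a unimodular Hermitian $O_{K,\ell}$-module of rank one. So $L_\ell W_\ell(u)$ is the number of ideals of $O_{K,\ell}$ whose relative norm is generated by $\xi=(\theta+u)/2\theta$. This element has trace 1, and its norm is a unit times $n(u)$. If $k>0$, then $\ell$ splits in $F$, the two components of $\xi$ have valuations $0$ and $k$, and $\chi_1(\ell)=\chi_2(\ell)$. The formula follows. In Case B, $\Lambda_\ell$ is the orthogonal sum of unimodular lattices in $V_\ell^+$ and $V_\ell^-$, and the same count applies with $\xi=n(u)/\mathcal D$.

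(b) By (4.1), (4.2) and homogeneity, it suffices to bound
$$\ell^j\operatorname{vol}\{\Theta_u\equiv0\bmod\ell^j\}=\sum_{t\in\ell^{-j}\mathbb Z/\mathbb Z}\int_{\mathbb Z_\ell^3}\psi(t\Theta_u).$$
Let $\Gamma$ be the Gram matrix of $\Theta_u$, with elementary divisors $\ell^{\gamma_1}\mid\ell^{\gamma_2}\mid\ell^{\gamma_3}$. Squaring the integral shows that its absolute value is at most $\operatorname{vol}\{y\in\mathbb Z_\ell^3:t\Gamma y\in\mathbb Z_\ell^3\}^{1/2}$. So the sum is at most
$$\sum_{i\ge0}\ell^i\prod_{m=1}^3\min\big(1,\ell^{(\gamma_m-i)/2}\big)\ll(1+\gamma_3)\,\ell^{(\gamma_1+\gamma_2)/2}.$$
Here $\gamma_1+\gamma_2=\operatorname{ord}_\ell e(u)$ and $\gamma_3\le k+3$.

(c) In Case A, let $u'\equiv u\pmod{4\ell n(u)}$. Then
$$\frac{\theta+u'}{\theta+u}=1+\frac{(u'-u)(\theta-u)}{n(u)}$$
is the square of a unit of $\mathbb Z_\ell[\theta]$. Multiplication by this unit carries $X_u$ to $X_{u'}$, and it preserves $\Lambda_\ell$ and the measures.

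In Case B, consider a zero $\mu$ of $P_u$ modulo $\ell^{2k+3}$. Its gradient is nonzero modulo $\ell^{k+2}$. Otherwise Euler's identity would give $\Gamma(\mu_1,\mu_2,1)^{\mathsf T}\equiv0$, and hence $\ell^{k+2}\mid2n(u)$. By Hensel's lemma, $\operatorname{dens}P_u$ is determined by $P_u$ modulo $\ell^{2k+3}$.

(d) In Case B, the conic is smooth modulo $\ell$. Its number of affine points is $\ell+1$ minus the number of projective zeros of $Q$, which does not depend on $u$.

In Case A, by (a) and symmetry we may assume that $\ell\mid D_1$. By the proof of (c), $W_\ell(u)$ depends only on the nonzero residue of $u$, so it can be computed in $SL_2(\mathbb F_\ell)$. The reduction of $\phi_1$ is a nonzero nilpotent matrix. So for each $\gamma\in\mathbb F_\ell^\times$, a matrix of determinant $\gamma$ conjugates $\phi_1$ to $\gamma\phi_1$. Hence $W_\ell(\gamma u)=W_\ell(u)$ whenever $\gamma$ is the determinant of a matrix commuting with $\phi_2$. This includes all squares, and it includes all $\gamma$ if $\ell\nmid D_2$. Boundedness follows from (b).

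(e) Case A is immediate from the description of $W_\ell$ as a density. In Case B, if $\ell\mid\gcd(a,b,c)$, then $P_u\equiv u\cdot\mu+1\pmod\ell$, and so $W_\ell\le1$.

Let $r_i$ be the number of roots of $a\mu_1^2+u_1\mu_1+1$ modulo $\ell^i$. Integrate the approximations to (4.1) over $u_2$, and group the terms by $i=\operatorname{ord}_\ell\mu_2$. Fatou's lemma gives
$$\omega_\ell\le(1-1/\ell)\sum_{i\ge0}r_i\ell^{-i}.$$
If $\ell\mid a$, then $r_i\le1$. If $\ell\nmid2a(u_1^2-4a)$, then $r_i=1+\left(\frac{u_1^2-4a}\ell\right)$ for $i\ge1$. In all cases $r_i\le2\ell^{\lfloor i/2\rfloor}$ by (Q). ∎

## 5. Small sets and the archimedean place

**Lemma 8.** *Let $\mathcal A\subset\{u\in\mathcal B:n(u)\ne0\}$ have at most $\delta|\mathcal B|$ elements. Then*
$$\sum_{u\in\mathcal A}R(u)\le\mathcal H\Delta^{o(1)}\delta^{1/2}.$$

*Proof.* Lemmas 5, 6 and 7(a),(b) give $R(u)\le\mathcal H\Delta^{o(1)}e(u)^{1/2}/|\mathcal B|$. By Cauchy–Schwarz, it suffices to prove that $\sum_{u}e(u)\le\Delta^{o(1)}|\mathcal B|$, where the sum is over $u\in\mathcal B$ with $n(u)\ne0$. Since $e(u)\mid\mathcal D$, it suffices to show that each value $e$ is taken at most $\Delta^{o(1)}|\mathcal B|/e$ times.

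In Case A, $e(u)=4\gcd(D_1',D_2',u)\le4U$, and the claim is clear.

In Case B, $e$ divides $4a-u_1^2$, $4c-u_2^2$ and $2b-u_1u_2$, and
$$4n(u)=(4a-u_1^2)(4c-u_2^2)-(2b-u_1u_2)^2.$$
If $u_1^2\ne4a$, then $e\le12a\le12c$. By (Q), there are at most $\Delta^{o(1)}\sqrt{a/e}\,\sqrt{c/e}$ such $u$. If $u_1^2=4a$, then $2b-u_1u_2$ is a nonzero multiple of $e$ of size $O(\sqrt{ac})$. This leaves $O(\sqrt{ac}/e)$ choices. ∎

Now take $v=\infty$ and $0<\eta\le1/4$. We claim that
$$\lambda_\infty(x_1,x_2)\ll\log\Delta,\qquad m_\infty\le3\eta\log\Delta+O_\eta(\mathcal H).\tag{5.1}$$

Let $\varrho$ be the hyperbolic distance in $SL_2(\mathbb Z)\backslash\mathbb H$ between the points with invariants $x_1$ and $x_2$. Then
$$\lambda_\infty(x_1,x_2)\le3\log^+(1/\varrho)+O(1).\tag{5.2}$$
On compact sets this holds because $j$ has ramification index at most 3. Near the cusp, $1/j$ is a local coordinate asymptotic to $e^{2\pi iz}$, which gives $|x_1-x_2|/\max|x_i|\gg\min(1,\varrho)$.

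The distance $\varrho$ is attained by some $g\in\Lambda$ with $q(g)=1$. Scale both period lattices to covolume 1, and write $g(z)=\alpha z+\beta\bar z$. Then $|\alpha|=\cosh(\varrho/2)$ and $|\beta|=\sinh(\varrho/2)$. Put $u=\pi(g)$. In Case A, $|u|=U\cosh\varrho$. In Case B, $q(g^+)=\cosh^2(\varrho/2)$ and $n(u)=-\mathcal D\sinh^2(\varrho/2)$.

So if $\varrho\le1$, then $u\in\mathcal B$ and $|n(u)|\asymp\mathcal D\varrho^2$. Since $n(u)$ is a nonzero integer, $\varrho\gg1/\Delta$. This gives the first part of (5.1).

On each line, at most $O(1+\Delta^{-\eta}U)$ points satisfy $|n(u)|\ll\mathcal D\Delta^{-2\eta}$. By Lemma 8, the proportion of conjugate pairs with $\varrho\le\Delta^{-\eta}$ is at most $\mathcal H\Delta^{-\eta/2+o(1)}$. Apply the first part of (5.1) to these pairs and (5.2) to the others. This proves the second part.

## 6. Multiplicities at finite places

**Lemma 9.** *For every prime $p$ we have $\lambda_p(x_1,x_2)\ll\log\Delta'$. If $p$ is not essential, then $m_p\ll(\log p)/p$. If $p$ is essential, then*
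$$m_p\ll\frac{\log p}p+\log p\sum_{u\in\mathcal B,\ n(u)>0}\operatorname{ord}_p(2n(u))\,R(u).\tag{6.1}$$

*Proof.* Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $W(\overline{\mathbb F}_p)[1/p]$, and take smooth models of the $E_i$ over $\mathcal O$. For an isomorphism $g:\bar E_1\to\bar E_2$, let $I_g$ be the smallest ideal modulo which $g$ lifts. Put $\nu(g)=\operatorname{ord}_pI_g$. By [GZ, Proposition 2.3],
$$\operatorname{ord}_p(x_1-x_2)=\tfrac12\sum_g\nu(g),$$
and there are at most 24 terms. We distinguish three situations.

*(i) A nonzero multiple of $g$ lifts to $\mathcal O$.* We claim that $\nu(g)\le1/(p-1)$. Otherwise $I_g$ has topologically nilpotent divided powers, so $g$ induces a map of de Rham cohomology over $\mathcal O$. A nonzero multiple of this map respects the Hodge filtrations. The filtrations are direct summands, so the map itself respects them. By Grothendieck–Messing theory $g$ lifts to $\mathcal O$, contradicting $x_1\ne x_2$.

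This covers all primes that split in some $K_i$. Indeed, if an isomorphism exists at such a prime, then the reductions are ordinary and $K_1=K_2$. Both $\operatorname{Hom}(E_1,E_2)$ and $\operatorname{Hom}(\bar E_1,\bar E_2)$ then have rank 2.

From now on the reductions are supersingular, and we identify them through $g$. The curves $E_i$ correspond to values $t_i\in\mathcal O$ of the parameter of the universal deformation ring $W(\overline{\mathbb F}_p)[[t]]$, and $\nu(g)=\operatorname{ord}_p(t_1-t_2)$. By Gross [Gr, Proposition 5.3], if $s_i\ge1$, then
$$\operatorname{ord}_pt_i=\frac1{p^{s_i}+p^{s_i-1}}\quad\text{or}\quad\operatorname{ord}_pt_i=\frac1{2p^{s_i}},\tag{6.2}$$
according as $p$ is inert or ramified in $K_i$. If $s_i=0$, the lift is canonical and $\operatorname{ord}_pt_i\ge1/2$.

*(ii) Case B with $s_1\ne s_2$.* The $t_i$ have different valuations, so $\nu(g)\le1/p$. Together with (i), this settles all inessential primes.

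*(iii) The prime $p$ is essential, and no nonzero multiple of $g$ lifts.* Put $u=\pi(g)$. Since $q$ is positive definite, $u\in\mathcal B$ and $n(u)>0$. We claim that
$$\nu(g)\ll\operatorname{ord}_p(2n(u)).\tag{6.3}$$

By symmetry we may assume that $s=s_1\ge s_2$. In Case A, consider the three homomorphisms $g$, $g\sqrt{D_1}$, $\sqrt{D_2}\,g$. In Case B, consider $g$ together with a basis of $\operatorname{Hom}(E_1,E_2)$. All three lift modulo $I_g$. Their Gram determinant has order at most $4s+\operatorname{ord}_p(8n(u))$, and one of their $2\times2$ minors has order at most $2s+\operatorname{ord}_p(4d_1)$.

Let $a_1\le a_2\le a_3$ be the Gross–Keating invariants of their span. We have $a_1=0$ because $q(g)=1$. By the definition of these invariants, the span has a basis whose Gram matrix has $(i,j)$ entry of order at least $(a_i+a_j)/2$. Hence
$$a_2\le2s+\operatorname{ord}_p(4d_1),\qquad a_2+a_3\le4s+\operatorname{ord}_p(8n(u)).$$

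Gross and Keating [GK, Proposition 5.4] compute the length of the locus, in the deformation space of the pair of curves, where all three homomorphisms lift. For $a_1=0$, their formula is at most
$$\sum_{0\le i\le a_2/2}(a_2+a_3+1-4i)\,p^i.$$
The ring of this locus maps to $\mathcal O/I_g$, and its image has length at least $p^s\nu(g)$. To see this, use the chain of ideals generated by the powers of $t_1$, together with (6.2). If $s=0$, use the powers of $p$ instead. Therefore
$$\nu(g)\le\sum_{0\le i\le a_2/2}\big(\operatorname{ord}_p(8n(u))+1+4(s-i)\big)\,p^{i-s}\ll1+\operatorname{ord}_pn(u),$$
since $i\le s$ for odd $p$, and $i\le s+2$ for $p=2$.

For odd $p$, the ternary form $\Theta_u$ is anisotropic over $\mathbb Q_p$, so it is not unimodular. Thus $p\mid n(u)$, and (6.3) follows.

Averaging (i) and (6.3) over the orbit gives (6.1). The pointwise bound follows from (i)–(iii), since $n(u)\ll\Delta'^2$. ∎

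## 7. The sieve

We need a weighted form of the argument of Erdős and Shiu [Sh].

**Lemma 10.** *Let $\mathcal P$ be a set of odd primes. Let $\rho:\mathcal P\to\{0,1,2\}$, and put $\rho(d)=\prod_{\ell\mid d}\rho(\ell)$. For $w$ in a finite set, let $A(w)\ge0$, and let $M(w)\le Y^{500}$ be a positive integer composed of primes of $\mathcal P$. Suppose that $X,Z\ge0$, and that*
$$\Big|\sum_{d\mid M(w)}A(w)-X\frac{\rho(d)}d\Big|\le Z\tau(d)$$
*for all $d\le Y^4$ composed of such primes. If $G$ is multiplicative with $0\le G\le\tau$, and $Y$ is large, then*
$$\sum_wA(w)G(M(w))\ll X\prod_{\ell\in\mathcal P,\ \ell\le Y}\Big(1+\frac{(G(\ell)-1)\rho(\ell)}\ell\Big)+ZY^5.$$

*Proof.* All primes below lie in $\mathcal P$. Put
$$V_-=\prod_{\ell\le Y}\Big(1-\frac{\rho(\ell)}\ell\Big),\qquad V_+=\prod_{\ell\le Y}\Big(1+\frac{G(\ell)\rho(\ell)}\ell\Big).$$
The product in the statement is $\asymp V_-V_+\gg(\log Y)^{-2}$. Put also $\rho^*(m)=\rho(m)\prod_{\ell\mid m}(1-\rho(\ell)/\ell)^{-1}$.

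Let $m\le Y^2$ and $2\le z\le Y$. Consider the $w$ such that $m\mid M(w)$ and every prime factor $\ell\le z$ of $M(w)$ divides $m$. By Selberg's upper bound sieve [HR, Theorem 4.1], their total weight is
$$\ll XV_-\Big(\frac{\log Y}{\log z}\Big)^2\frac{\rho^*(m)}m+ZY^{2+o(1)}.\tag{7.1}$$
We apply this for $O(Y^2\log Y)$ pairs $(m,z)$. Since $G(M)\le Y^{o(1)}$, the error terms contribute $O(ZY^5)$ in total.

List the prime powers exactly dividing $M=M(w)$ in increasing order of the prime. Let $m$ be the longest initial product that is at most $Y^2$. Let $r$ be the least prime factor of $M/m$, with $r=\infty$ if $M=m$. Put $B=500$.

*First case: $r>Y$.* Then $G(M/m)\le2^B$. Use (7.1) with $z=Y$, together with $\sum_{m\le Y^2}G(m)\rho^*(m)/m\ll V_+$. The contribution is $O(XV_-V_+)$.

*Second case: $e^{10B}\le r\le Y$ and $m>Y$.* Choose the integer $s\ge1$ with $Y^{1/(s+1)}<r\le Y^{1/s}$. Then $G(M/m)\le2^{B(s+1)}$, and all prime factors of $m$ are at most $Y^{1/s}$. Rankin's trick with $\delta=Bs/\log Y\le1/10$ gives
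$$\sum_m\frac{G(m)\rho^*(m)}m\le Y^{-\delta}\prod_{\ell\le Y^{1/s}}\Big(1+\frac{G(\ell)\rho(\ell)}{\ell^{1-\delta}}+O(\ell^{-9/5})\Big)\ll e^{-Bs}V_+.$$
Here we used $\sum_{\ell\le Y^{1/s}}(\ell^\delta-1)/\ell\ll1$. By (7.1) with $z=Y^{1/(s+1)}$, the contribution is
$$\ll XV_-V_+\sum_{s\ge1}(s+1)^2\,2^{B(s+1)}e^{-Bs}\ll XV_-V_+.$$

*Remaining cases.* Suppose that $r\le Y$ and $m\le Y$. Then the power of $r$ in $M$ exceeds $Y$, and the least power of $r$ exceeding $Y$ is squarefull and at most $Y^2$. Otherwise $m>Y$ is composed of primes below $e^{10B}$. In both cases $M$ has a squarefull divisor in $(Y^{1/2},Y^2]$. Summing the hypothesis over these divisors gives a contribution of at most $XY^{-1/4+o(1)}+ZY^{1+o(1)}$, which is acceptable. ∎

The next lemma controls the average over lines. It is uniform in $a$, which may be very small compared with $c$.

**Lemma 11.** *In Case B with $v=p$, put $\Pi(u_1)=\prod_{\ell\le Y,\ \ell\nmid2pa}\omega_\ell$. The mean of $\Pi(u_1)^2$ over the integers with $u_1^2<4a$ is $O(1)$, uniformly in $Y$.*

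*Proof.* By Lemma 7(e),
$$\Pi\ll\exp\sum_{\ell\le Y,\ \ell\nmid2a}\frac{\epsilon_\ell(u_1)}\ell,\qquad \epsilon_\ell(u_1)=\Big(\frac{u_1^2-4a}\ell\Big)+C\cdot1_{\ell\mid u_1^2-4a},$$
with $C$ absolute. Since $u_1^2-4a$ is a negative discriminant, (2.2) shows that the primes $\ell>4a$ contribute at most $O(1)$ to the sum. The primes in $(a^{1/8},4a]$ contribute $O(1)$ by Mertens' theorem. We may therefore restrict the sum to $\ell\le a^{1/8}$ and assume that $a$ is large. In particular, $\Pi^2\ll(\log a)^{C'}$ for an absolute $C'\ge1$.

Each $\epsilon_\ell$ is bounded, has period $\ell$, and has mean $O(1/\ell)$. Split the sum as $\sigma_1+\sigma_2+\sigma_3$ at the points $\frac14\log a$ and $(\log a)^{C'}$.

* The function $e^{2\sigma_1}$ has period at most $\sqrt a$. Its mean over a period is $\prod_\ell(1+O(\ell^{-2}))\ll1$.
* By Mertens' theorem, $\sigma_2\ll1$.
* For $\ell\ne\ell'$, the mean of $\epsilon_\ell\epsilon_{\ell'}$ over our range is $O(1/(\ell\ell')+\ell\ell'/\sqrt a)$. So $\sigma_3^2$ has mean $\ll(\log a)^{-C'}+a^{-1/4}$.

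Thus the proportion of $u_1$ with $\sigma_3>1$ is $O((\log a)^{-C'})$, and these contribute $O(1)$ to the mean of $\Pi^2$. For all other $u_1$ we have $\Pi^2\ll e^{2\sigma_1}$. ∎

**Proposition 12.** *Let $0<\eta\le1/4$, and let $p$ be a prime for which $\Delta'\ge\Delta^\eta$. Then*
$$m_p\ll_\eta\mathcal H\Big(\frac{\log p}p+1_{p\mid D_1D_2}\frac{\log p}{p^{1/4}}+\Delta^{-\eta/10^4}\Big).$$

*Proof.* Constants in this proof may depend on $\eta$. By Lemma 9, we may assume that $\Delta$ is large in terms of $\eta$ and that $p$ is essential. We may also assume that $p\ll\mathcal D$, since otherwise the sum in (6.1) vanishes. Put $Y=U^{1/100}$, so that $Y\gg\Delta^{\eta/400}$.

In Case B, only lines with $u_1^2<4a$ contribute to (6.1). On a contributing line, the polynomial $n(w)$ has nonzero discriminant. This discriminant is $\mathcal D$ in Case A and $\mathcal D(4a-u_1^2)$ in Case B.

For each such line, let $\Sigma$ be the set of primes dividing $2pD_1D_2\operatorname{disc}(n)$. Their product is $\Delta^{O(1)}$. Put $\Sigma_1=\Sigma$ in Case A. In Case B, obtain $\Sigma_1$ from $\Sigma$ by removing the divisors of $\gcd(a,b,c)$. By (3.1), $p\in\Sigma_1$. For $n(w)\ne0$, let $k(w)$ be the part of $|n(w)|$ composed of primes in $\Sigma_1$, and let $M(w)$ be the part composed of primes outside $\Sigma$.

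**Step 1: points with $k(w)>Y$.** Let $\gamma$ be the $\Sigma_1$-part of the content of the polynomial $n(w)$. In Case A, $\gamma=1$. In Case B, $\gamma$ divides $a$, $bu_1$ and $b^2+cu_1^2$. Hence it divides $b^3$ and $cu_1^3$. By the definition of $\Sigma_1$, it is then coprime to $c$. Therefore
$$\gamma\mid\gcd(a,u_1^3).\tag{7.2}$$

Among the lines with $u_1\ne0$, those with $\gcd(a,u_1)>Y^{1/6}$ have proportion at most $\Delta^{o(1)}Y^{-1/6}$. If the line $u_1=0$ satisfies this inequality, then its proportion is $O(a^{-1/2})=O(Y^{-1/12})$.

On every other line, and in Case A, we have $\gamma\le Y^{1/2}$. By Rankin's trick, $k(w)$ has only $\Delta^{o(1)}$ possible values on the line. By (Q), each value exceeding $Y$ occurs with proportion at most $\Delta^{o(1)}Y^{-1/4}$.

So at most $\Delta^{o(1)}Y^{-1/12}|\mathcal B|$ points have $k(w)>Y$. We also have $\log p\cdot\operatorname{ord}_p(2n)\ll\log\Delta$. By Lemma 8, these points contribute $O(\mathcal HY^{-1/25})$ to (6.1).

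**Step 2: distribution of the factors at bad primes.** Fix a line. Put
$$A(w)=\operatorname{ord}_p(2n(w))\prod_{\ell\in\Sigma_1\setminus\{p\}}W_\ell(w)$$
if $n(w)\ne0$ and $k(w)\le Y$, and put $A(w)=0$ otherwise. The same formula defines a function on $\prod_{\ell\in\Sigma_1}\mathbb Z_\ell$. Its mean $\bar A$ satisfies
$$\bar A\le J\prod_{\ell\in\Sigma_1\setminus\{p\}}\omega_\ell,\qquad J=\int_{\mathbb Z_p}\operatorname{ord}_p(2n(w))\,dw.\tag{7.3}$$
We claim that, for every $d$ with no prime factor in $\Sigma$ and every $w_0$,
$$\sum_{|w|\le4U,\ w\equiv w_0\ (d)}A(w)=\frac{8U\bar A}d+O(U^{2/3}).\tag{7.4}$$

Split the sum according to the value $k\le Y$ of $k(w)$. We may assume that $p\mid2k$, since otherwise $A$ vanishes. By Lemma 7(b),(c), the factors and conditions at the primes of $\Sigma_1$ dividing $2k$ define a function of period at most $8k^5$, bounded by $\Delta^{o(1)}k^{1/2}$.

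At each other prime $\ell\in\Sigma_1$, the factor is $W_\ell\cdot1_{\ell\nmid n(w)}$. This is zero if $n$ vanishes identically modulo $\ell$. Otherwise, by Lemma 7(d), it equals
$$\alpha_\ell-\alpha_\ell1_{\ell\mid n(w)}+\beta_\ell\Big(\frac w\ell\Big).$$
The indicator is supported on at most two residue classes. The last term occurs only in Case A with $\ell\mid\gcd(D_1',D_2')$.

Expanding the product writes $A$ as a sum of at most $\Delta^{o(1)}Y^6$ terms, with coefficients of size at most $\Delta^{o(1)}Y^{1/2}$. Each term is the indicator of a residue class times a Jacobi symbol to a coprime squarefree modulus $m$. Either $m=1$, or we are in Case A and $m\mid\gcd(D_1',D_2')$, so that $m\le U$. By the Pólya–Vinogradov inequality, the sum of each term differs from its expected value by $O(U^{1/2}\log U)$. Since $Y=U^{1/100}$, this proves (7.4).

**Step 3: sieving on a line.** Apply Lemma 10 to the points with $n(w)\ne0$. Take $\mathcal P$ to be the complement of $\Sigma$, take $G=1*\chi_1$, and let $\rho(\ell)$ be the number of roots of $n$ modulo $\ell$. These roots are simple. So (7.4) gives the hypothesis of the lemma with $X=8U\bar A$ and $Z\ll U^{2/3}$. Also $M(w)\ll\mathcal D\ll U^4$, so $M(w)\le Y^{500}$.

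By Lemma 7(a), $G(M(w))=\prod_{\ell\notin\Sigma}L_\ell W_\ell(w)$. For $\ell\notin\Sigma$, the same lemma gives
$$L_\ell\omega_\ell=1+\frac{(G(\ell)-1)\rho(\ell)}\ell+O(\ell^{-2}),\qquad L_\ell\omega_\ell\ge\tfrac13.$$
Hence
$$\sum_wA(w)G(M(w))\ll U\bar A\prod_{\ell\le Y,\ \ell\notin\Sigma}L_\ell\omega_\ell+U^{3/4}.$$

We now combine this with Lemma 6 and (7.3), using the following facts.

* For $\ell\in\Sigma\setminus\Sigma_1$, we have $W_\ell\le1$.
* Only $O(1)$ primes of $\Sigma$ exceed $Y$, and each contributes a bounded factor.
* We have $\omega_\ell\le1$ in Case A, and also for $\ell\mid a$ in Case B.
* By Mertens' theorem and (2.1), $L(1)^{-1}\prod_{\ell\le Y}L_\ell\ll\mathcal H$.

Put $\Pi=1$ in Case A, and let $\Pi$ be as in Lemma 11 in Case B. On each line we obtain
$$\sum_{w:\ n(w)>0,\ k(w)\le Y}\operatorname{ord}_p(2n(w))\,R(w)\ll\frac{\mathcal HU}{|\mathcal B|}\big(J\,\Pi+U^{-1/5}\big).\tag{7.5}$$

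**Step 4: summing over lines.** There are $\asymp|\mathcal B|/U$ contributing lines. If $n$ is nonzero modulo $p$, then (Q) gives $J\ll1/p$. By Lemma 11, such lines contribute $O(1/p)$ to the mean of $J\Pi$.

Otherwise we are in Case B, and (7.2) gives $p\mid\gcd(a,u_1)$. By (3.1), $p\mid D_1D_2$ and $p^2\nmid\gamma$, so $J\ll1$. These lines have proportion $O(1/p+a^{-1/2})=O(p^{-1/2})$. By Cauchy–Schwarz and Lemma 11, they contribute $O(p^{-1/4})$ to the mean of $J\Pi$.

Sum (7.5) over the lines, multiply by $\log p$, and add the contribution from Step 1. By (6.1), this proves the proposition. ∎

## 8. Proofs of the theorems

**Proof of Theorem 4.** Fix $0<\eta\le1/4$, and suppose that $|D_1|=\Delta$. If $\Delta'<\Delta^\eta$ for a prime $p$, then $p^{2s_1}>\Delta^{3/4}$. There is at most one such prime, and Lemma 9 gives $m_p\ll\eta\log\Delta$ for it. Proposition 12 applies to all other primes.

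Let $|S|\le\Delta^\kappa$ with $\kappa\le\eta/10^4$. Then
$$\sum_{p\in S}\frac{\log p}p\ll1+\kappa\log\Delta,\qquad\sum_{p\mid D_1D_2}\frac{\log p}{p^{1/4}}\ll(\log\Delta)^{3/4}.$$
The second bound follows by splitting the sum at $p=\log\Delta$. Together with (5.1) and $H\gg\log\Delta$, these estimates give
$$m_\infty+\sum_{p\in S}m_p\le H\Big(C\eta+C_\eta\kappa+C_\eta(\log\Delta)^{-1/4}\Big),$$
where $C$ is absolute. Choose first $\eta$, then $\kappa$, and then $\Delta_0$. ∎

**Proof of Theorem 1.** Let $d=[\mathbb Q(x_1,x_2):\mathbb Q]$. Then $d\,m_p=\operatorname{ord}_p\mathcal N\cdot\log p$. By definition,
$$\log|x_1-x_2|\ge\log\max(1,|x_1|,|x_2|)-\lambda_\infty(x_1,x_2).$$
Singular moduli are algebraic integers, so averaging over conjugates gives $\log\mathcal N\ge d(H-m_\infty)$. Apply Theorem 4 with $\varepsilon/2$. We obtain $\log\mathcal N\ge dH/2>0$, and
$$\sum_{p\in S}\operatorname{ord}_p\mathcal N\cdot\log p\le\varepsilon dH/2\le\varepsilon\log\mathcal N.\qquad∎$$

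**Proof of Theorem 2.** The roots $\xi$ of $P_D$ are conjugate algebraic units. The map
$$\xi\mapsto x=(\xi^{24}-16)^3/\xi^{24}$$
sends them bijectively to the singular moduli of discriminant $D$; see [YZ] and [LYY, §1]. In particular, $h(x)\le72h(\xi)+O(1)$.

Let $\mathbb E$ denote the average over ordered pairs of distinct roots $\xi_1$ of $P_{D_1}$ and $\xi_2$ of $P_{D_2}$. We allow $D_1=D_2$. Such pairs exist, since $-7$ is the only discriminant $\equiv1\pmod8$ of class number one.

Since $x$ is an integral Laurent polynomial in the unit $\xi$, the difference $\xi_1-\xi_2$ divides $x_1-x_2$. Suppose that $|\xi_1-\xi_2|=\delta\max|\xi_i|$ with $\delta\le1/2$. Then
$$|x_1-x_2|\ll\delta\max(|\xi_1|^{48},|\xi_1|^{-24})\ll\delta\max(1,|x_1|).$$
So, for every pair,
$$\log|\xi_1-\xi_2|\ge\log\max|\xi_i|-\lambda_\infty(x_1,x_2)-O(1).$$

Since $\mathbb E\log|\xi_i|=0$, Jensen's inequality gives
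$$\mathbb E\log\max|\xi_i|=\tfrac12\,\mathbb E\big|\log|\xi_1|-\log|\xi_2|\big|\ge\max_ih(\xi_i)\ge H/72-O(1).$$
When $D_1=D_2$, omitting the diagonal only increases the middle average.

Let $S$ be the set of primes dividing the discriminant or resultant, and suppose that $|S|\le\Delta^\kappa$. The pairs form a union of Galois orbits. Apply Theorem 4 with $\varepsilon=1/100$ to each orbit. By the product formula and the divisibility above,
$$H/72-O(1)\le\mathbb E\Big(\lambda_\infty(x_1,x_2)+\sum_{p\in S}\lambda_p(x_1,x_2)\Big)\le H/100.$$
This is impossible for large $\Delta$. ∎

**Proof of Theorem 3.** We use a gap principle, in the spirit of Charles [Ch]. Constants may depend on $\alpha$ and $S$. Put $\delta_v(y,z)=\log^+(1/|y-z|_v)$. For distinct singular moduli $y,y'$ and any $z$, the triangle inequality gives
$$\min\big(\delta_v(y,z),\delta_v(y',z)\big)\le\lambda_v(y,y')+\log2.\tag{8.1}$$
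By (5.1) and Lemma 9, the right side is $O(\log\Delta)$, where $\Delta$ is the larger absolute discriminant of $y$ and $y'$.

Suppose that $x-\alpha$ is an $S$-unit and that the discriminant $D$ of $x$ is large. Let $y_1,\dots,y_r$ be the conjugates of $x$, and put $H=h(x)$. The height of $1/(x-\alpha)$ is at least $H-O(1)$, and only the places above $S\cup\{\infty\}$ contribute to it. So there are $v\in S\cup\{\infty\}$ and a conjugate $\alpha'$ of $\alpha$ such that the numbers $\delta_j=\delta_v(y_j,\alpha')$ satisfy
$$\sum_j\delta_j\gg rH.$$

Order them so that $\delta_1\ge\delta_2\ge\cdots$. By (8.1), $\delta_j\ll\log|D|\ll H$ for $j\ge2$. Summing (8.1) over all pairs of conjugates and applying Theorem 4 gives $\sum_j(j-1)\delta_j=o(r^2H)$. For each fixed $\gamma>0$, splitting at $j-1=\gamma r$ gives
$$\sum_{j\ge2}\delta_j\le O(\gamma rH)+\gamma^{-1}o(rH).$$
Hence $\sum_{j\ge2}\delta_j=o(rH)$, and therefore
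$$\delta_1\gg rH\ge\log\Big|j\Big(\frac{D+\sqrt D}2\Big)\Big|\gg\sqrt{|D|}.$$

If two such discriminants with $|D|<|D^*|$ give the same pair $(v,\alpha')$, then (8.1) yields $\sqrt{|D|}\ll\log|D^*|$. There are finitely many pairs $(v,\alpha')$, and each therefore accounts for $O(\log^*X)$ discriminants up to $X$. ∎

## References

[BHK] Yu. Bilu, P. Habegger, L. Kühne, *No singular modulus is a unit*, IMRN (2020); arXiv:1805.07167.

[Ca] F. Campagna, *Effective bounds on differences of singular moduli that are S-units*, Math. Proc. Cambridge Philos. Soc. 174 (2023); arXiv:2102.06396.

[Ch] F. Charles, *Exceptional isogenies between reductions of pairs of elliptic curves*, Duke Math. J. 167 (2018).

[GK] B. Gross, K. Keating, *On the intersection of modular correspondences*, Invent. Math. 112 (1993).

[Gr] B. Gross, *On canonical and quasi-canonical liftings*, Invent. Math. 84 (1986).

[GS] A. Granville, H. Stark, *ABC implies no "Siegel zeros" for L-functions of characters with negative discriminant*, Invent. Math. 139 (2000).

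[GZ] B. Gross, D. Zagier, *On singular moduli*, J. reine angew. Math. 355 (1985).

[Ha] P. Habegger, *Singular moduli that are algebraic units*, Algebra Number Theory 9 (2015).

[HMR] S. Herrero, R. Menares, J. Rivera-Letelier, *There are at most finitely many singular moduli that are S-units*, Compos. Math. 160 (2024); arXiv:2102.05041.

[HR] H. Halberstam, H.-E. Richert, *Sieve Methods*, Academic Press, 1974.

[HY] B. Howard, T. Yang, *Singular moduli refined*, in *Arithmetic Geometry and Automorphic Forms*, International Press, 2011.

[Kh] I. Khayutin, *Joint equidistribution of CM points*, Ann. of Math. 189 (2019).

[Li] Y. Li, *Singular units and isogenies between CM elliptic curves*, Compos. Math. 157 (2021); arXiv:1810.13214.

[LY] Y. Li, T. Yang, *On a conjecture of Yui and Zagier*, Algebra Number Theory 14 (2020); arXiv:1911.09589.

[LYY] Y. Li, T. Yang, D. Ye, *On a conjecture of Yui and Zagier II*, arXiv:2502.18892.

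[MV] H. Montgomery, R. Vaughan, *Multiplicative Number Theory I*, Cambridge University Press, 2007.

[NT] Y. Nakkajima, Y. Taguchi, *A generalization of the Chowla–Selberg formula*, J. reine angew. Math. 419 (1991).

[On] T. Ono, *On the Tamagawa number of algebraic tori*, Ann. of Math. 78 (1963).

[Sh] P. Shiu, *A Brun–Titchmarsh theorem for multiplicative functions*, J. reine angew. Math. 313 (1980).

[W] T. Wang, *Prescribed complex multiplication in reductions of elliptic curves*, arXiv:2608.17639.

[YZ] N. Yui, D. Zagier, *On the singular values of Weber modular functions*, Math. Comp. 66 (1997).
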